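# A set of integers whose representation function is asymptotic to log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r_A(n)$ be the number of ordered representations of $n$ as a sum of two elements of $A\subseteq\mathbb N$. Erdős conjectured that $r_A(n)/\log n$ cannot tend to a finite nonzero limit. We disprove this: every $c>0$ occurs as the limit, with no exceptional set. We also construct a basis with $r_A(n)\ll\log n/\log\log n$, improving Erdős's bound $O(\log n)$.

## 1. Introduction

### Previous results

Answering a question of Sidon, Erdős [7] constructed a random set with $c_1\log n\le r_A(n)\le c_2\log n$ for all large $n$. He conjectured that no set satisfies $r_A(n)\sim c\log n$ with $c>0$. See [8]; this is Problem 66 in [1].

Erdős and Sárközy [8] showed that $r_A(n)-f(n)=o(\sqrt{f(n)})$ is impossible when $f$ increases to infinity and $f(n)=o(n/\log^2n)$. They also attained the error $O(\sqrt{f(n)\log n})$ for regular $f\ge C\log n$. Random constructions therefore give $r_A\sim f$ when $f(n)/\log n\to\infty$; see also Táfula [16]. Slower growth is known when a set of density zero is ignored, most recently by Kuang and Wang [13].

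The Erdős–Turán conjecture [9] states that $r_A$ is unbounded for every basis $A$. Its strong form asserts that $\limsup r_A(n)/\log n>0$, and Táfula [16, 17] conjectured that this upper limit is at least $1$. Ruzsa [14] found a basis with $r_A$ bounded in mean square. To my knowledge, the best pointwise bound for a basis has remained $O(\log n)$; see [6] for an explicit constant.

### New results

**Theorem 1.** There is a nondecreasing function $f_0\to\infty$, with $f_0(2x)\sim f_0(x)$ and $f_0(x)=o(\log x)$, that has the following property. Let $f$ be positive and nondecreasing, with $f(2x)\sim f(x)$ and $f_0(x)\le f(x)\le\log^2x$ for large $x$. Then some $A\subseteq\mathbb N$ satisfies $r_A(n)\sim f(n)$.

In particular, for every $c>0$ there is a set $A$ with
$$\lim_{n\to\infty}\frac{r_A(n)}{\log n}=c.$$

**Theorem 2.** There is a set $A\subseteq\mathbb N$ with $1\le r_A(n)\ll\log n/\log\log n$ for all large $n$.

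Theorem 1 disproves Erdős's conjecture. Either theorem disproves the strong form of the Erdős–Turán conjecture. The original form remains open.

### Method

In Erdős's random set, a relative error $\varepsilon$ in $r_A(n)$ has probability $n^{-O(\varepsilon^2)}$, which is too large for a union bound over $n$. We select large algebraic *packets* of integers instead of single integers. Then $r_A(n)$ essentially counts the selected edges of a graph on the packets. The integers $n\asymp N$ give only $N^{o(1)}$ different graphs, so the union bound succeeds. The main difficulty is to ensure that two packets rarely represent the same integer twice.

Our argument for this resembles the scheme of Chen, Liu, Yang and Ye [3], which builds on Bukh's random algebraic method [2]. One proves an independence statement for algebraic evaluations, chooses one random slice that works for all configurations at once, and finishes with a degree bound. Lemma 4 is our common slice.

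We borrow several ideas:

- Unions of parabolas come from Ruzsa [14] and Cilleruelo, Ruzsa and Vinuesa [5].
- Layered norms with carry control come from Shi and Dong [15].
- Digitwise products of modular bases appear in [11].
- Randomly shifted products appear in [10].

## 2. Conventions

A *system* in an abelian group is a finite indexed family $\mathcal S=(S_\sigma)$ of finite sets, called *classes*. Classes may overlap. Put $\|\mathcal S\|=\sum_\sigma|S_\sigma|$ and
$$Z_{\sigma\sigma'}(n)=\#\{(x,x')\in S_\sigma\times S_{\sigma'}:x+x'=n\}.$$
A *representation* of $n$ is such a quadruple $(\sigma,\sigma',x,x')$. It is *repeated* if $Z_{\sigma\sigma'}(n)\ge2$. Let $\nu(n)$ count all representations of $n$, and let $\nu^*(n)$ count the repeated ones.

Suppose vertices are selected independently and a family of vertex sets is given. Let $X$ count the wholly selected members, let $\mu=\mathbb EX$, and let $D$ be the largest number of pairwise disjoint selected members. Counting ordered disjoint $j$-tuples gives
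$$\Pr(D\ge t)\le\frac{\mu^j}{t(t-1)\cdots(t-j+1)}\qquad(j\le t).$$
Hence
$$\Pr(D\ge t)\le\mu^t/t!,\qquad \Pr\big(D\ge(1+2\varepsilon)\mu\big)\le(1+\varepsilon)^{-\varepsilon\mu}.\tag{1}$$
These bounds apply in particular to counts of independent events. Janson's inequality [12, Theorem 2.14] states that
$$\Pr\big(X\le(1-\varepsilon)\mu\big)\le\exp\Big(-\frac{\varepsilon^2\mu^2}{2(\mu+\Delta)}\Big),\tag{2}$$
where $\Delta$ is the expected number of ordered pairs of distinct intersecting selected members.

We freely use the divisor bound and the prime number theorem in a fixed progression.

## 3. A system in the plane

**Proposition 3.** For every $\varepsilon\in(0,1)$ there are an integer $K$ and a reduced residue class $\mathcal C$ with the following property. For every large prime $p\in\mathcal C$ there is a system $\mathcal S$ in $\mathbb F_p^2$ such that:

- **(a)** $\|\mathcal S\|=Kp$, and $\nu(n)=(1\pm\varepsilon)K^2$ for all $n$.
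- **(b)** $Z_{\sigma\sigma'}(n)\le2$ and $\nu^*(n)\le\varepsilon K^2$ for all $n,\sigma,\sigma'$.
- **(c)** There are at most $p^{\varepsilon/K^2}$ classes.

Fix integers
$$h=\lceil10/\varepsilon\rceil,\qquad T>3h^2/\varepsilon,\qquad J=2^{T+1}+1.$$
Take $d>TJ$ sufficiently large, and put $K=hd$ and $Q=K!$. Once $K$ is fixed, implied constants in this section may depend on it.

### 3.1. Parabolas

Let $a\mapsto e_a\in\{\pm1\}$ be a random completely multiplicative function, and let $a,b$ range over $1,\dots,K$. The expectation of $\sum_s(\sum_{a+b=s}e_ae_b)^2$ is at most the number of quadruples in $[1,K]^4$ with square product, which is $K^{2+o(1)}$. By Cauchy–Schwarz we may fix the signs so that
$$\sum_s\Big|\sum_{a+b=s}e_ae_b\Big|\le\varepsilon K^2.\tag{3}$$
By quadratic reciprocity, there is a reduced class $\mathcal C$ whose primes satisfy $p\equiv3\pmod4$ and $\chi(a)=e_a$ for $a\le K$. Here $\chi$ is the Legendre symbol modulo $p$.

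Our classes will be obtained by partitioning each of the parabolas
$$P_a=\{(a\theta,\ a(\theta^2-1)):\theta\in\mathbb F_p\},\qquad1\le a\le K.$$
Let $n=(u,v)$ and $s=a+b$. Points of $P_a$ and $P_b$ with parameters $\theta,\theta'$ sum to $n$ exactly when, for some $z$,
$$\theta=u/s+bz,\qquad\theta'=u/s-az,\qquad abs^2z^2=D_n(s),\tag{4}$$
where $D_n(X)=X^2+vX-u^2$. There are $1+e_ae_b\chi(D_n(s))$ solutions. Thus (3) gives (a), and all multiplicities are at most $2$.

The discriminant $v^2+4u^2$ vanishes only for $n=0$, in which case $D_n=X^2$. So distinct polynomials $D_n$ lie in distinct square classes of $\mathbb F_p(X)$. Each polynomial arises from at most two points $n$.

For $2\le s\le2K$, choose $w_n(s)\in\mathbb F_p$ with
$$(Qs\,w_n(s))^2=\pm D_n(s).\tag{5}$$
This is possible because $-1$ is a nonsquare. Put $\kappa=3/(Td^2)$, so that $\kappa<\varepsilon/K^2$, and fix a prime $q\in\mathcal C\cap[p^\kappa,2p^\kappa]$.

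### 3.2. A common slice

**Lemma 4.** Let $U=-U\subseteq\mathbb F_p$ satisfy $|U|\gg p/q$ and $|U+U|\ll p/q$. There are $\gamma_1,\dots,\gamma_{d^2}\in\mathbb F_p$ such that, for every $n$, fewer than $J$ values of $s$ satisfy
$$w_n(s)\ne0\quad\text{and}\quad\gamma_iw_n(s)\in U\text{ for all }i.\tag{6}$$

*Proof.* Fix a set $I$ of $J$ values of $s$, and write $\mathbf w_n=(w_n(s))_{s\in I}$.

*Step 1: a subspace of $\mathbb F_p^I$ of dimension at most $T$ contains $\mathbf w_n$ for at most $2^{J+1}T$ points $n$.*

Otherwise it contains $\mathbf w_{n_0},\dots,\mathbf w_{n_T}$ with distinct polynomials $D_{n_j}$ and the same pattern of signs in (5). Take a nontrivial relation $\sum_j\beta_j\mathbf w_{n_j}=0$. The product over all choices of signs
$$\prod_{\pm}\Big(\sum_{j=0}^T\pm\beta_j\sqrt{D_{n_j}(X)}\Big)$$
is a polynomial of degree at most $2^{T+1}<J$ that vanishes on $I$. It is nonzero, because square roots of elements in distinct square classes are linearly independent. This is a contradiction.

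*Step 2: for all but $O(q^{TJ})$ points $n$, a uniformly random $\gamma\in\mathbb F_p$ satisfies*
$$\Pr(\gamma w_n(s)\in U\text{ for all }s\in I)\ll q^{-T}.\tag{7}$$

Let $V=U+U$ and $\phi=(1_V*1_V)/|U|$. Then $\phi\ge1_U$. In the expansion $\phi(x)=\sum_\xi\hat\phi(\xi)e^{2\pi i\xi x/p}$ we have
$$0\le\hat\phi(\xi)\le\frac{|V|^2}{p|U|}\ll\frac1q,\qquad\sum_\xi\hat\phi(\xi)=\phi(0)=\frac{|V|}{|U|}\asymp1.$$
Let $\boldsymbol\xi\in\mathbb F_p^I$ have independent coordinates with distribution $\hat\phi/\phi(0)$. The left side of (7) is at most $\phi(0)^J\Pr(\boldsymbol\xi\cdot\mathbf w_n=0)$. Call $n$ *exceptional* if $\Pr(\boldsymbol\xi\cdot\mathbf w_n=0)\ge q^{-T}$.

A subspace of codimension greater than $T$ contains $\boldsymbol\xi$ with probability $O(q^{-T-1})$, since on it some $T+1$ coordinates are determined by the others. Draw $J$ independent copies of $\boldsymbol\xi$, and fix an exceptional $n$. With probability at least $(q^{-T}/2)^J$, each copy is orthogonal to $\mathbf w_n$ and enlarges the span of its predecessors whenever that span has codimension greater than $T$.

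In that event, the common annihilator of the copies has dimension at most $T$ and contains $\mathbf w_n$. By Step 1, any one outcome does this for only $O(1)$ points $n$. So there are $O(q^{TJ})$ exceptional points.

*Step 3.* If $\mathbf w_n\neq0$, the left side of (7) is always at most $|U|/p\ll1/q$. Choose the $\gamma_i$ independently and uniformly. The probability that (6) holds throughout $I$ for some $n$ is
$$\ll p^2q^{-Td^2}+q^{TJ-d^2}=o(1).$$
There are only $O(1)$ sets $I$. ∎

### 3.3. Lifting to a number field

Choose complex numbers $\alpha_a$ with $\alpha_a^2=e_aa$. Let $\mathcal O$ be the ring of integers of $\mathbb Q(\alpha_1,\dots,\alpha_K)$, and let $g$ be the degree of this field. Both $p$ and $q$ split completely. Fix prime ideals with $\mathcal O/\mathfrak p=\mathbb F_p$ and $\mathcal O/\mathfrak q=\mathbb F_q$.

Let $\|x\|$ be the largest absolute value of a conjugate of $x$. Nonzero elements of an ideal of norm $N$ have $\|x\|\ge N^{1/g}$. By Minkowski's second theorem, the ideal therefore has a $\mathbb Z$-basis of vectors of length $O(N^{1/g})$. It has $\asymp R^g/N$ elements in the ball $\|x\|\le R$ whenever $R\ge N^{1/g}$. It follows that
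$$U=\{x\bmod\mathfrak p:\ x\in\mathfrak q,\ \|x\|\le p^{1/g}\}$$
satisfies the hypotheses of Lemma 4. Fix the resulting $\gamma_i$.

Let $\Phi$ be the half-open fundamental parallelepiped of such a basis of $\mathfrak p$. Each $\theta\in\mathbb F_p$ has a unique lift $\tilde\theta\in\mathcal O\cap\Phi$. Partition $\Phi$ into $O(1)$ parts of diameter at most $p^{1/g}$. The *colour* of $\theta$ consists of the part containing $\tilde\theta$ and the residue of $\tilde\theta$ modulo $2Q^2\mathcal O$. There are $O(1)$ colours.

Put $c_{ab}=Q\alpha_b/\alpha_a\in\mathcal O$, so that $c_{ab}c_{ba}=Q^2$. When (4) has two solutions, (5) shows that $w_n(s)\ne0$ and that their parameters on $P_a$ are
$$\theta_\pm=u/s\pm c_{ab}w_n(s).\tag{8}$$

**Claim.** Let $c=c_{ab}$ and $m,w\in\mathbb F_p$. Suppose $m+cw$ and $m-cw$ have the same colour. Then $w$ has a unique lift $\hat w\in\mathcal O$ with $\|\hat w\|<p^{1/g}/2$, and the lifts of $m\pm cw$ in $\Phi$ are $\tilde m\pm c\hat w$.

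*Proof.* The difference of the two lifts is divisible by $2Q^2$, so it equals $2c\hat w$ for some $\hat w\in\mathcal O$. This $\hat w$ lifts $w$, and $\|\hat w\|\le\sqrt K\,p^{1/g}/(2Q)<p^{1/g}/2$. Uniqueness follows from the minimum length in $\mathfrak p$. The midpoint of the two lifts lies in $\mathcal O$, reduces to $m$, and lies in $\Phi$ by convexity. So it is $\tilde m$. ∎

### 3.4. The classes

Identify $\mathbb F_q^{d^2}$ linearly with $\bigoplus_j\mathbb F_{q^j}$, where $j=1,3,\dots,2d-1$. Following [15], put
$$\Psi(y)=\sum_j\operatorname{Norm}_{\mathbb F_{q^j}/\mathbb F_q}(y_j).$$
If $z\ne0$, the polynomial
$$\Psi(y+Xz)-\Psi(y-Xz)\in\mathbb F_q[X]\tag{9}$$
is nonzero and has degree less than $2d$. Indeed, if $j$ is the largest index with $z_j\neq0$, its leading term is $2\operatorname{Norm}(z_j)X^j$.

Partition $P_a$ according to the colours of all the $\gamma_i\theta$ and the value $\Psi\big((\widetilde{\gamma_i\theta}\bmod\mathfrak q)_i\big)$. This gives $O(q)$ classes, which proves (c).

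Fix $n$ and a value $s$ for which (6) fails. Suppose that a pair $(a,b)$ with $a+b=s$ gives a repeated representation. Then the parameters (8) lie in the same class.

Apply the Claim with $m=\gamma_iu/s$ and $w=\gamma_iw_n(s)$ for each $i$. We obtain lifts $\tilde m_i,\hat w_i$ that do not depend on $(a,b)$. Since (6) fails, some $\hat w_i$ lies outside $\mathfrak q$. So $c_{ab}\bmod\mathfrak q$ is a root of one fixed nonzero polynomial (9).

For fixed $s$, the residues $c_{ab}\bmod\mathfrak q$ are distinct, because $c_{ab}^4=Q^4b^2/a^2$ and $q$ is large. Hence at most $2d$ pairs with this sum give repeated representations. Altogether,
$$\nu^*(n)\le2(2K\cdot2d+JK)\le10dK\le\varepsilon K^2.$$
This proves Proposition 3. ∎

## 4. A system on a block of binary digits

We identify $\mathbb Z/2^\ell\mathbb Z$ with the integers in $[0,2^\ell)$. For a system in this group and $t\in\mathbb Z$, the *integer matrix* of $t$ is $(Z_{\sigma\sigma'}(t))_{\sigma,\sigma'}$, computed with addition in $\mathbb Z$.

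**Proposition 5.** Given an integer $L\ge10$ and $\delta\in(0,1/2)$, there is a constant $C$ such that the following holds for all large $\ell$. Let $\mathcal T$ be any family of subsets of $\mathbb Z/2^\ell\mathbb Z$ with $\sum_{T\in\mathcal T}|T|^2\le2^{(1-3/L)\ell}$. Then this group has a system $\mathcal S$ such that:

- **(B1)** $\mu:=\|\mathcal S\|^2/2^\ell$ lies in $[1,C]$, and $\nu(n)=(1\pm\delta)\mu$ for all $n$.
- **(B2)** $Z_{\sigma\sigma'}(n)\le2^L$ and $\nu^*(n)\le\delta\mu$ for all $n,\sigma,\sigma'$.
- **(B3)** There are at most $2^{10\ell/L}$ classes and at most $2^{10\ell/L}$ distinct integer matrices.
- **(B4)** $\sum_\sigma|S_\sigma|^2\le2^{(1-4/L)\ell}$.
- **(B5)** $|S_\sigma\cap(n-T)|\le C$ for all $\sigma$, all $n$ and all $T\in\mathcal T$.

It matters later that the bound $2^L$ does not depend on $\delta$. Also, (B1) applied to $n=2x$ shows that each point $x$ lies in at most $2C$ classes.

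*Proof.* Put $Y=2^{\ell/(2L)}$, and take $H$ large in terms of $L$ and $\delta$. For $j=1,\dots,L$ in turn, apply Proposition 3 with
$$\varepsilon_j=1/(HK_1^2\cdots K_{j-1}^2).$$
This gives $K_j$ and a system $\mathcal S^{(j)}$ in $\mathbb F_{p_j}^2$, for a prime $p_j\in[Y/2H,Y/H]$. In this proof, implied constants without a subscript may depend on $L$ and $\delta$.

**Radices.** Choose integers $B_1,\dots,B_{2L-1}\in[Y,2Y]$ independently and uniformly. Put $Q_j=B_1\cdots B_{2j}$ for $0\le j<L$.

A fixed nonzero integer of size less than $2^\ell$ is divisible by $Q_j$ with probability at most $Y^{-2j+o(1)}$. By Markov's inequality we can fix the radices so that, for every $j$, the sets of $\mathcal T$ together contain at most $Y^{2L-6-2j+o(1)}$ pairs of distinct elements congruent modulo $Q_j$. Thus
$$\text{each }T\in\mathcal T\text{ has at most }1+Y^{L-j-2}\text{ elements in each residue class mod }Q_j.\tag{10}$$

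Write $x=\sum_{i=1}^{2L}y_i(x)B_1\cdots B_{i-1}$, with $0\le y_i<B_i$ for $i<2L$. For $x<2^\ell$, the last digit is less than the real number $B_{2L}:=2^\ell/(B_1\cdots B_{2L-1})$, and $B_{2L}\ge4^{-L}Y$. Define
$$\pi:[0,2^\ell)\to G=\prod_j\mathbb F_{p_j}^2,\qquad\pi(x)_j=(y_{2j-1},y_{2j})\bmod p_j.$$
In coordinates $2j-1$ and $2j$, cut the nonnegative integers into consecutive intervals of length $p_j$. A *cell* is a product of such intervals that meets $\prod_i[0,B_i)$. The number $N_c$ of cells is $O(1)$, and $\pi$ is injective on each cell.

**The system.** Choose independent uniformly random functions $f_j:\prod_{i<j}\mathbb F_{p_i}^2\to\mathbb F_{p_j}^2$. Let $\mathcal S'$ be the system in $G$ with classes
$$\{g:\ g_j-f_j(g_1,\dots,g_{j-1})\in S^{(j)}_{\sigma_j}\text{ for all }j\}.$$
A class of $\mathcal S$ is specified by a cell, a class of $\mathcal S'$, and values $g_1,\dots,g_9$. It consists of those $x$ in the cell for which $\pi(x)$ lies in that class and begins with those values. Discard empty classes. Only the proof of (B5) will use the randomness of the $f_j$.

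Representations in $\mathcal S'$ can be built one coordinate at a time. So every target in $G$ has $(1+O_L(1/H))P$ of them, where $P=\prod_jK_j^2$, and multiplicities are at most $2^L$.

Two representations with the same classes give a repeated representation in the first coordinate where they differ. So every target has $O_L(P/H)$ repeated representations.

**(B1) and (B2).** Fix $n\in[0,2^\ell)$ and put $x'=(n-x)\bmod2^\ell$. Call a cell *regular* if, for each $i$, its $i$th side avoids $\lfloor B_i\rfloor$, $y_i(n)$ and $y_i(n+2^\ell)$. All but a fraction $O_L(1/H)$ of the cells are regular.

A regular cell maps bijectively onto $G$. On it, the integer $x+x'$ and all carries in this addition are constant, so $\pi(x)+\pi(x')$ is constant. On any other cell this sum takes at most $4^L$ values. Hence $\nu(n)=(1+O_L(1/H))N_cP$. Since $\mu$ is the average of $\nu$, (B1) follows.

Now take two representations of $n$ that use the same pair of cells. Their vectors of digit sums differ by less than $2Y/H$ in each coordinate. Their integer sums therefore differ by less than $2^\ell$, and so are equal. This forces the vectors of digit sums to be equal. Both representations thus have the same target in $G$, and (B2) follows from the bounds for $\mathcal S'$.

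**(B3).** The number of classes is $O(Y^{18+L/H})\le Y^{20}=2^{10\ell/L}$.

For an integer $t$, each of the fewer than $4^L$ carry patterns determines a target in $G$. Arrange the partial representations of this target in an ordered tree. At depth $j$ there are at most $2^jK_1^2\cdots K_j^2$ nodes. Record at each node only its pair of classes of $\mathcal S^{(j)}$. By Proposition 3(c) and the choice of $\varepsilon_j$, there are $O(Y^{O_L(1/H)})=O(Y)$ possibilities for all these recorded trees together.

The actual points in the first nine levels are determined by $t\bmod Q_9$, which takes $O(Y^{18})$ values. Finally, record which pairs of cells occur above each leaf, in $O(1)$ ways. These data determine the integer matrix. So there are $O(Y^{19})\le Y^{20}$ matrices.

**(B4).** Each class has size $O(Y^{L-9})$, and $\|\mathcal S\|=O(Y^L)$. So the sum is at most $Y^{2L-8}$.

**(B5).** Say that $g$ *passes test $j$* if $g_j-f_j(g_1,\dots,g_{j-1})$ lies in a class of $\mathcal S^{(j)}$. For a given $g$, the tests are independent and each succeeds with probability $O(1/Y)$.

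Fix $T$ and $n$, and put $X=\pi(n-T)$. By (10), at most $O(1+Y^{L-j-2})$ points of $X$ have a given prefix of length $j<L$.

Fix a prefix of length $j\le L-2$. Call an extension of it by one coordinate *live* if some point of $X$ with that extended prefix passes tests $j+2,\dots,L$. Different extensions are live independently. The expected number of live extensions is
$$O(Y^{L-j-2}\cdot Y^{-(L-j-1)})=O(1/Y).$$
By (1), more than $6L$ are live with probability $O(Y^{-6L-1})$. There are $O(Y^{6L})$ choices of a nonempty $T$, of $n$ and of the prefix. We can therefore fix the $f_j$ so that this never happens.

The points of $X$ that pass all tests then have at most $(6L)^{L-1}$ prefixes of length $L-1$. Each such prefix belongs to $O(1)$ points of $X$. ∎

## 5. The random set

### 5.1. Parameters

For $i\ge i_0$, put
$$\ell_i=2^i,\qquad m_i=k_i\ell_i,\qquad L_i=k_i^2,\qquad\delta_i=\exp(-2^{k_i^4}).$$
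Here the integers $k_i$ start at a large absolute constant, satisfy $k_i\le k_{i+1}\le k_i+1$, and tend to infinity very slowly.

More precisely, we shall impose finitely many conditions of the form "$\ell_i$ exceeds a given function of $k_i$". These functions depend neither on the sequence nor on $f$. All the conditions can therefore be met by taking $i_0$ large and increasing $k_i$ rarely.

For $m_i\le m<m_{i+1}$, write $i(m)=i$, $k(m)=k_i$ and $\ell(m)=\ell_i$. Then $k(m)\ell(m)\le m<3k(m)\ell(m)$. Put $b(m)=m\,k(m)^{-1/3}$. For large $x$, define
$$f_0(x)=\sup_{2^{m_{i_0}}\le y\le x}\ k(\lfloor\log_2y\rfloor)^{-1/10}\log y.$$
This function has the growth properties stated in Theorem 1.

### 5.2. Layout of the digits

A *block of level $i$* is a set of bit positions $J=[j\ell_i,(j+1)\ell_i)$. It is *active at scale $m$*, where $m\ge m_{i_0}$, if
$$J\subseteq[b(m),\,m-b(m))\qquad\text{and}\qquad m+J\subseteq[m_i+k_i^{1/4}\ell_i,\ m_{i+1}).$$
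Since $m_{i+1}\ge2m_i$, blocks active at $m$ have level $i(m)$ or $i(m)+1$. Suppose that two intersecting blocks, of levels $i<i'$, are active at $m$ and $m'$ respectively. The second condition then gives
$$m'-m>k_{i'}^{1/4}\ell_{i'}.\tag{11}$$

In particular, the blocks active at one scale $m$ are disjoint, and there are at most $3k(m)$ of them. The remaining positions in $[0,m)$ form the *free set* $F_m$. It is a union of at most three intervals, and it contains the first and last $\lfloor b(m)\rfloor$ positions.

We choose systems $\mathcal S_i$ inductively, by Proposition 5 with parameters $L_i,\delta_i,\ell_i$. The family $\mathcal T_i$ is defined as follows. Consider each level-$i$ block $J\subseteq[0,m_{i+1})$ and each scale $m'<m_{i+1}$ such that all blocks active at $m'$ that meet $J$ have level less than $i$. Prescribe a class of the appropriate earlier system on each of these smaller blocks, and zeros elsewhere in $J$. Put the resulting set of strings into $\mathcal T_i$, for every such prescription. By (B4),
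$$\sum_{T\in\mathcal T_i}|T|^2\le m_{i+1}^2\,2^{(1-4/L_i)\ell_i}\le2^{(1-3/L_i)\ell_i},$$
as Proposition 5 requires. Write $\mathcal S_J=\mathcal S_i$ when $J$ has level $i$.

### 5.3. Packets

A *packet of scale $m$* is specified by the bits on $F_m$, with leading bit $1$, and by a class of $\mathcal S_J$ for each active block $J$. Its elements are the integers in $[2^{m-1},2^m)$ that obey this specification. Different specifications count as different packets, even if they overlap.

Put
$$d_m=\prod_{J\text{ active at }m}\frac{\|\mathcal S_J\|}{2^{|J|}},\qquad\rho(x)=\sqrt{\frac{f(x)}{\pi x}}.$$
Select each packet $\alpha$ of scale $m$ independently, with probability $p_\alpha=\min\{1,\rho(\min\alpha)/d_m\}$. **Let $A$ be the union of the selected packets.**

By (B1), $d_m\ge2^{-(m-|F_m|)/2}$. Also, the elements of a packet share their leading $\lfloor b(m)\rfloor$ bits. Therefore
$$p_\alpha\ll m\,2^{-|F_m|/2},\qquad p_\alpha=(1+o(1))\rho(x)/d_m\quad(x\in\alpha,\ m\to\infty).\tag{12}$$

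## 6. Proof of Theorem 1

Let $2^{M-1}\le n<2^M$ with $M$ large. Put
$$k=k(M),\quad\ell=\ell(M),\quad M_0=\lceil M-k^{1/4}\ell\rceil,\quad\delta=\exp(-2^{(k-1)^4}),\quad B=2^{4k^3}.$$
Implied constants are now absolute, except in $O_k(1)$, which denotes a bound depending only on $k$. By the slow growth of $k_i$, we may assume that all such bounds are at most $\log M$.

Form a weighted graph $\Gamma_n$ on the packets, with loops allowed. The weight of $\{\alpha,\beta\}$ is the number of $(x,x')\in\alpha\times\beta$ with $x+x'=n$, and the edges are the pairs of positive weight. The larger scale in any edge is $M-1$ or $M$. An edge is *near* if it is not a loop and both its scales are at least $M_0$. An edge is *selected* if its endpoints are.

By (11),
$$\text{any two blocks active at scales in }[M_0,M]\text{ are equal or disjoint.}\tag{13}$$
We shall often use the following observation. If $x+x'=n$, then the strings on any interval $I$ of positions satisfy
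$$x_I+x'_I+c\equiv n_I\pmod{2^{|I|}}\quad\text{for some }c\in\{0,1\}.\tag{14}$$

### 6.1. Weights

**Lemma 6.** Every edge has weight $O_k(1)$. Every near edge has weight at most $B$.

*Proof.* Let $\alpha,\beta$ have scales $m\ge m'$. We count the possible strings $x_J$ on each of the at most $3k$ blocks $J$ active at $m$, using (14).

If $J$ is also active at $m'$, then (B2) gives at most $2\cdot2^{(k+1)^2}$ strings. If $J$ meets no block active at $m'$, there are at most two. By (13), these are the only cases for a near edge.

In the remaining case, (11) shows that the blocks active at $m'$ that meet $J$ have lower level than $J$. The strings $x'_J$ then lie in a translate of a member of $\mathcal T_i$, where $i$ is the level of $J$. So (B5) gives $O_k(1)$ strings. ∎

### 6.2. Only isolated near edges matter

**Lemma 7.** Almost surely, for all large $n$, all but $O_k(1)$ selected edges of $\Gamma_n$ are near edges that meet no other selected edge.

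*Proof.* Fix $m\in\{M-1,M\}$ and $m'\le m$. Write $F=F_m$ and $F'=F_{m'}$, and put
$$a=|F\cap F'|,\quad u=|(F\setminus F')\cap[0,m')|,\quad u'=|F'\setminus F|,\quad h=|F\cap[m',m)|.$$
Each of these four sets is a union of $O(1)$ intervals. We have $|F|=a+u+h$ and $|F'|=a+u'$.

Two counting facts hold at every scale up to $M$.

- By (B3), there are $2^{O(\ell)}$ ways to choose the classes on all the active blocks.
- On an interval $I$ covered by active blocks, the elements of all packets of that scale together show at most $2^{|I|/2+O(\ell)}$ strings. This follows from (B1), since each block has length at most $2\ell$.

An edge between scales $m$ and $m'$ is determined by its classes and by the free bits of any one of its representations. So (14) gives at most $2^{a+(u+u')/2+O(\ell)}$ such edges. In the same way, a packet of scale $m$ has at most $2^{u'/2+O(\ell)}$ neighbours of scale $m'$. A packet of scale $m'$ has at most $2^{u/2+O(\ell)}$ neighbours of scale $m$.

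Multiplying by the probabilities (12) gives the following bounds.

| Quantity | Bound on its expectation |
|---|---|
| Selected non-loop edges between the two scales | $2^{-h/2+O(\ell)}$ |
| Selected scale-$m'$ neighbours of a given scale-$m$ packet | $2^{-a/2+O(\ell)}$ |
| Selected scale-$m$ neighbours of a given scale-$m'$ packet | $2^{-(a+h)/2+O(\ell)}$ |

We always have $h\ge\min\{b(m),m-m'\}-1$. For $m'<M_0$ this gives $h\gg k^{1/4}\ell$. Also, (14) leaves only $O(1)$ choices for the free bits of a packet with a loop, so there are $2^{O(\ell)}$ loops. Hence the expected number of selected edges that are not near is at most $2^{-\ell}$. The expected number of selected near edges is at most $2^{O(\ell)}$.

If $m'\ge b(m)$, then $a\ge\min\{b(m),b(m')\}\gg k^{1/3}\ell$. If $m'<b(m)$, then $h\gg k^{2/3}\ell$. Moreover, the low free bits of a scale-$m$ packet determine at most one complementary summand of bit length less than $b(m)$. This integer lies in $O_k(1)$ packets.

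Thus, after setting aside $O_k(1)$ neighbours of small scale, every packet has at most $2^{-ck^{1/3}\ell}$ selected neighbours in expectation, for an absolute $c>0$. It follows that
$$\mathbb E\,\#\{\text{ordered pairs of distinct intersecting selected near edges}\}\le2^{-\ell}.\tag{15}$$

Apply (1) with $t=20k$, noting that $2^{-20k\ell}\le2^{-6M}$. There are at most $2^M$ integers $n$ and at most $2^{2M}$ relevant packets. By the Borel–Cantelli lemma, almost surely the following hold for all large $n$:

- Every packet has $O_k(1)$ selected neighbours.
- There are no $20k$ disjoint selected edges that are not near.
- There are no $20k$ disjoint selected paths of two near edges.

Take maximal disjoint families of the last two kinds. Every selected edge other than an isolated near edge lies within bounded distance of their $O(k)$ vertices in the selected graph. The degree bound completes the proof. ∎

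### 6.3. Expectations

Let $\mu_n$ be the expected number of selected near edges. Let $\mu_n^*$ be the expected number of those that have weight at least $2$.

**Lemma 8.** We have $2\mu_n\sim f(n)$ and $\mu_n^*\ll k\delta f(n)$.

*Proof.* All blocks active at scales in $[M_0,M]$ lie below position $t=\lfloor M-k^{1/2}\ell\rfloor$. Consider $2^t$ consecutive integers $x$ for which $x$ and $n-x$ have fixed bit lengths $m,m'\ge M_0$. We count the triples $(x,\alpha,\beta)$ with $x\in\alpha$ and $n-x\in\beta$, choosing the low $t$ bits from the bottom up.

By (13) there are three cases, and the counts hold whatever the incoming carry.

- A bit that is free at both scales gives $2$ choices.
- A block active at exactly one scale gives $\|\mathcal S_J\|$ choices.
- A block active at both scales gives $(1\pm\delta)\|\mathcal S_J\|^2/2^{|J|}$ choices.

So the number of triples is
$$(1+O(k\delta))\,2^td_md_{m'}.\tag{16}$$

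Suppose that $\{\alpha,\beta\}$ has weight at least $2$, and compare the triple with a second representation in $\alpha\times\beta$. The lowest position where they differ is the same for both summands, so it lies in a block active at both scales. The incoming carry at that block is the same for both representations. The triple therefore uses a repeated representation there. By (B2), such triples form a fraction $O(k\delta)$ of (16).

The range $x,\,n-x\ge2^{M_0-1}$ splits into $O(M)$ stretches on which both bit lengths are constant. Cut each stretch into intervals of length $2^t$ and one shorter remainder. On each full interval, $\rho(x)\rho(n-x)$ is constant up to a factor $1+o(1)$.

The count (16) is also an upper bound for a remainder. After weighting by $p_\alpha p_\beta$, all remainders together contribute $O(M2^{t-M_0}f(n))\le\delta f(n)$. Loops contribute $o(1)$. So (12) gives the bound on $\mu^*_n$, and also
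$$2\mu_n=(1+o(1))\sum_{x,\,n-x\ge2^{M_0-1}}\frac{\sqrt{f(x)f(n-x)}}{\pi\sqrt{x(n-x)}}+o(f(n)).$$
The sum is asymptotic to $f(n)$. Indeed, $2^{M_0}=o(n)$, the function $f$ is nondecreasing and slowly varying, and $\int_0^1(y(1-y))^{-1/2}dy=\pi$. ∎

### 6.4. There are few graphs

**Lemma 9.** As $n$ ranges over $[2^{M-1},2^M)$, the weighted graph of near edges takes at most $2^{O(Mk^{-1/3})}$ values.

*Proof.* Call a block *common* if it is active at every scale in $[M_0,M]$. A position $y$ lies in a common block provided that $4Mk^{-1/3}\le y\le M-4Mk^{-1/3}$ and that $M+y$ is more than $10k^{1/4}\ell$ away from every $m_i$. So only $O(Mk^{-1/3})$ positions lie outside the common blocks. Record the bits of $n$ in those positions.

For each common block $J$, record the four integer matrices of $n_J-c+2^{|J|}c'$, where $c,c'\in\{0,1\}$. By (B3), these matrices have $2^{O(M/k^2)}$ possibilities in total.

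These data determine every weight. To see this, fix the carries at the ends of the common blocks. The number of solutions in $\alpha\times\beta$ then factors into entries of the recorded matrices and counts on the intervals outside the common blocks. Those counts depend only on the recorded bits. Now sum over the carries. ∎

### 6.5. Conclusion

Put $\varepsilon=k^{-1/10}$ and $\lambda=f(2^M)$. Then $\lambda\sim f(n)$ and $\lambda\gg Mk^{-1/10}$.

Let $X_n$ be the number of selected near edges. Let $D_n$ be the size of a largest matching among them, and let $D_n^*$ be the same quantity for those of weight at least $2$.

By (1), (2), (15) and Lemma 8, the inequalities
$$X_n\ge(1-\varepsilon)\mu_n,\qquad D_n\le(1+2\varepsilon)\mu_n\tag{17}$$
fail with probability $O(e^{-c\varepsilon^2\lambda})$, for an absolute $c>0$. By (1) and Lemma 8, the inequality
$$D_n^*\le\varepsilon\lambda/B\tag{18}$$
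fails with probability at most $(O(k\delta B/\varepsilon))^{\varepsilon\lambda/B}\le e^{-\lambda}$. The last step holds because $\log(1/\delta)=2^{(k-1)^4}$ is much larger than $B/\varepsilon$.

For a given $M$, the events (17) and (18) depend on $n$ only through its weighted graph of near edges. By Lemma 9, the probability that one of them fails for some $n$ of bit length $M$ is at most
$$\exp\big(O(Mk^{-1/3})-c'Mk^{-3/10}\big),$$
with $c'>0$ absolute. This is summable over $M$. So, almost surely, (17) and (18) hold for all large $n$.

Each isolated selected near edge gives two ordered representations of $n$ in $A$. Its two summands are distinct, since otherwise it would meet a loop. Different isolated edges give different representations: if $x\in\alpha\cap\alpha'$ and $n-x\in\beta\cap\beta'$, then $\{\alpha,\beta'\}$ is also an edge. Lemmas 6 and 7 therefore give
$$2X_n-O_k(1)\le r_A(n)\le2D_n+2BD_n^*+O_k(1).$$
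By (17), (18) and Lemma 8, we conclude that $r_A(n)\sim f(n)$ almost surely. ∎

## 7. Proof of Theorem 2

This proof uses only the random shifts of Section 4, and its notation is independent of Sections 5 and 6.

By Ruzsa [14] and Chen [4], every group $\mathbb Z/m\mathbb Z$ has a subset $R_m$ that represents each element between $1$ and $288$ times. In particular, $|R_m|\ll\sqrt m$.

For $k\ge1$, put $Y_k=2^k$ and $N_k=Y_k^{20}$, and choose a prime $P_k\in(Y_k^9,2Y_k^9)$. Let $y_1,y_2,y_3$ be the lowest three digits of an integer in the mixed radix $(P_k,Y_k^7,Y_k^4)$. Let $A_k$ consist of the integers in $[N_k,2^{22}N_k)$ that pass the three tests
$$y_1\in R_{P_k},\qquad y_2\in R_{Y_k^7}+s_k(y_1),\qquad y_3\in R_{Y_k^4}+s_k'(y_1,y_2).$$
All the shifts are independent and uniform. The second and third tests succeed with probabilities $O(Y_k^{-7/2})$ and $O(Y_k^{-2})$.

Building representations digit by digit shows that each residue modulo $P_kY_k^{11}\in[N_k,2N_k]$ has between $1$ and $288^3$ representations. Hence $r_{A_k}=O(1)$ and $A_k+A_k\supseteq[4N_k,4N_{k+1})$. So $A=\bigcup_kA_k$ represents every large integer.

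Fix a large $k$, and write $Y=Y_k$, $N=N_k$ and $T=\bigcup_{j<k}A_j$. Each of the next three statements fails with probability $O(1/N)$.

**(a) Every residue class modulo $P_kY^7$ contains $O(1)$ elements of $T$.**

At most one member of the class is below $Y^{16}$, so consider only those $j$ with $2^{22}N_j>Y^{16}$. The class has $O(Y_j^4)$ members in the range of $A_j$, and they are distinct modulo $P_j$. They therefore lie in $A_j$ independently, each with probability $O(Y_j^{-11/2})$. The total expectation over these $j$ is $O(1/Y)$. Apply (1) and a union bound.

**(b) Every residue class modulo $P_k$ contains $O(Y)$ elements of $T$.**

For each $j<k$, split the class according to the residue modulo $P_j$. Each part has $O(1+Y_j^{11}/Y^9)=O(Y_j^2)$ members in the range of $A_j$. For large $j$ they have distinct second digits, so their third tests are independent. By (1), with the required probability, every part contributes $O(k)$ elements.

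The contributions of different parts are independent. Their total expectation is
$$\ll\sum_{j<k}Y_j^{9/2}\,(1+Y_j^{11}/Y^9)\,Y_j^{-11/2}\ll Y.$$
Apply Chernoff's inequality to the contributions truncated at $O(k)$. The failure probability for one class is $e^{-\Omega(Y/k)}$, which suffices.

**(c) For every $n\le2^{23}N$, we have $|A_k\cap(n-T)|\ll k/\log k$.**

Condition on a set $T$ that satisfies (a) and (b). For each $y_1\in R_{P_k}$, the set $n-T$ has $O(Y)$ members with that first digit, and $O(1)$ of them have any given second digit. The expected number of second digits for which some member passes the third test is $O(1/Y)$, and these events are independent. By (1), with the required probability, each $y_1$ contributes $O(1)$ elements for every $n$.

Different values of $y_1$ contribute independently. The expected number that contribute at all is $O(Y^{9/2}\cdot Y\cdot Y^{-11/2})=O(1)$. By (1), this number is $O(k/\log k)$ except with probability $N^{-2}$. A union bound over $n$ proves (c).

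By the Borel–Cantelli lemma, (c) almost surely holds for all large $k$. Every representation of $n$ has, for some $k$, one summand in $A_k$ and the other in $\bigcup_{j\le k}A_j$. This $k$ satisfies $N_k\le n\le2^{23}N_k$, which leaves at most two values, both $\asymp\log n$. Hence $r_A(n)\ll\log n/\log\log n$. ∎
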